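\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lemma*}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}

\title[Colorful intersections beyond prime powers]{Colorful Intersections and Tverberg Partitions beyond Prime Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $m$ families of $n$ convex sets in $\R^d$ such that any $m$ sets, one from each family, intersect. Dobbins, Holmsen and Lee proved that one of the families admits a Tverberg $k$-partition if $n>(\frac dm+1)(k-1)$ and $k$ is a prime power. Put $t=\lfloor d/m\rfloor+1$. We show that $n>t(k-1)+t\binom t2$ suffices for every $k$, which is optimal up to a term independent of $k$. For prime powers we show that $n\geq tk$ suffices, and that this is exact for two families in odd dimension when $k$ is large. When $m$ does not divide $d$, this confirms for all large $k$ their conjecture that the prime power assumption is unnecessary. The proof applies to continuous maps, and it gives a topological Tverberg theorem for every $k$ with $(d+1)k+O(d^3)$ vertices.
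\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In this paper a family is a finite indexed collection of sets, so members may be repeated. A {\em Tverberg $k$-partition} of a family of convex sets in $\R^d$ splits it into nonempty subfamilies $X_1,\dots,X_k$ for which the $k$ sets $\conv(\bigcup X_j)$ share a point. Families $F_1,\dots,F_m$ have the {\em colorful intersection property} if any $m$ sets, one taken from each family, share a point.

Let $N(d,m,k)$ be the least $n$ such that, among any $m$ families of $n$ convex sets in $\R^d$ with the colorful intersection property, some family admits a Tverberg $k$-partition. Tverberg's theorem \cite{tverberg} states that $N(d,1,k)=(d+1)(k-1)+1$, and the colorful Helly theorem \cite{barany} states that $N(d,d+1,k)=k$. Dobbins, Holmsen and Lee \cite{dhl} connected these results by proving, for $d\geq m$ and $k$ a prime power, that
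\begin{equation}\label{eq:dhl}
N(d,m,k)\leq \big\lfloor (\tfrac dm+1)(k-1)\big\rfloor+1.
\end{equation}
They showed that equality holds when $m$ divides $d$. They conjectured that \eqref{eq:dhl} is valid for every $k$, and they asked for a version in which the sizes and the numbers of parts may differ from family to family.

\medskip

The bound \eqref{eq:dhl} has recently been extended to continuous maps, again for prime powers; see the account in \cite[Section 1.4]{simon}. For general $k$, the best earlier estimate known to us applies \eqref{eq:dhl} to the next prime power, at a cost which is unbounded in $k$.

\subsection{Main results}
Our main result removes the prime power assumption and replaces $d/m$ by its integer part, at the price of a term which does not depend on $k$.

\begin{theorem}\label{thm:main}
Let $d,m\geq1$ and $k\geq2$ be integers, and put $t=\lfloor d/m\rfloor+1$. Let $F_1,\dots,F_m$ be families of $n$ convex sets in $\R^d$ with the colorful intersection property. Some $F_i$ admits a Tverberg $k$-partition in each of the following cases:
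\begin{enumerate}[\rm(i)]
\item $n>t\big(k-1+\binom t2\big)$;
\item $n\geq tk$, and either $k$ is a prime power or $t\leq2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The product construction of \cite{dhl}, carried out in a subspace of dimension $m(t-1)$, gives $N(d,m,k)>t(k-1)$. Theorem \ref{thm:main} therefore determines $N(d,m,k)$ to within $t\binom t2$ for all $d,m,k$, and to within $t-1$ for prime powers. If we write
\[d=m(t-1)+s,\qquad 0\leq s<m,\]
then the right side of \eqref{eq:dhl} is $t(k-1)+\lfloor s(k-1)/m\rfloor+1$. So for $s>0$ it exceeds the truth by an amount linear in $k$. For prime powers with $s(k-1)<m(t-1)$, in particular for $s=0$ and $t\geq2$, it remains the better bound.
\end{remark}

Comparing this expression with Theorem \ref{thm:main}(i) gives the following.

\begin{corollary}\label{cor:conj}
If $s>0$, then \eqref{eq:dhl} holds for every integer $k\geq 1+\frac ms\, t\binom t2$, and $k\geq2$.
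\end{corollary}

Although $tk$ is larger than the product construction suggests, it is often the exact answer.

\begin{theorem}\label{thm:sharp}
If $s\geq m/2$ and $k>t(t-1)$, then $N(d,m,k)\geq tk$. Hence $N(d,m,k)=tk$ if, in addition, $k$ is a prime power or $t=2$.
\end{theorem}

For example, $N(3,2,k)=2k$ for every $k\geq3$. Together with \eqref{eq:dhl}, the theorem settles the case of two families in every dimension $d\geq2$ for all prime powers $k>t(t-1)$.

\medskip

The families need not be treated alike. Given a prime $p$, call a triple of integers $(n,t,k)$ with $t\geq1$ and $k\geq2$ {\em $p$-admissible} if one of the following holds:
\begin{enumerate}[(a)]
\item $n>t\big(k-1+\binom t2\big)$;
\item $n\geq tk$ and $k$ is a power of $p$;
\item $n\geq tk$ and $t=2$.
\end{enumerate}

\begin{theorem}\label{thm:mixed}
Let $p$ be a prime, and let $(n_i,t_i,k_i)$, $1\leq i\leq m$, be $p$-admissible triples with $t_1+\dots+t_m>d$. If $F_1,\dots,F_m$ are families of convex sets in $\R^d$ with the colorful intersection property and $|F_i|=n_i$, then for some $i$ the family $F_i$ admits a Tverberg $k_i$-partition.
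\end{theorem}

Theorem \ref{thm:main} is the case of equal triples, since $mt>d$. The colorful Helly theorem is the case $t_1=\dots=t_{d+1}=1$.

\begin{remark}\label{rem:mixed}
Suppose $m\geq2$, $\sum t_i=d+1$, and the $k_i$ are large in terms of $d$. Then the sizes $n_i=t_ik_i$ are best possible, in the sense that the conclusion fails if just one of them is lowered by $1$. Also, \eqref{eq:dhl} suggests that $\sum (n_i-k_i+1)/(k_i-1)>d$ might be a sufficient condition. This is false already in the plane. Both claims are proved in Section \ref{sec:examples}.
\end{remark}

\begin{remark}
We do not prove the conjecture of \cite{dhl} in full. It is not settled here for values of $k$ below the threshold in Corollary \ref{cor:conj}, nor when $m$ divides $d$. In these cases we obtain it up to the additive term $t\binom t2$. We also leave open the exact value of $N(d,m,k)$ when $0<s<m/2$.
\end{remark}

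\subsection{An application to the topological Tverberg problem}
Theorem \ref{thm:mixed} is deduced from a statement about continuous maps. Write $\Delta^S$ for the simplex with vertex set $S$, and let
\[P=\Delta^{[n_1]}\times\dots\times\Delta^{[n_m]}.\]
For a nonempty $S\subset[n_i]$, let $P_i(S)$ be the face of $P$ in which the $i$th factor is replaced by $\Delta^S$.

\begin{theorem}\label{thm:top}
Let $(n_i,t_i,k_i)$ be as in Theorem \ref{thm:mixed}, and let $f$ be a continuous map from $P$ to $\R^d$, or to a compact polyhedron of dimension at most $d$. Then there are an index $i$ and pairwise disjoint nonempty sets $S_1,\dots,S_{k_i}\subset[n_i]$ with
\[f(P_i(S_1))\cap\dots\cap f(P_i(S_{k_i}))\neq\emptyset.\]
\end{theorem}

Taking $m=1$ and $t_1=d+1$, we obtain

\begin{corollary}\label{cor:top}
Let $d\geq1$ and $k\geq2$ be any integers, and let $n>(d+1)\big(k-1+\binom{d+1}2\big)$. For every continuous map $\Delta^{[n]}\to\R^d$ there are $k$ pairwise disjoint faces whose images share a point.
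\end{corollary}

\begin{remark}
When $k$ is a prime power, $(d+1)(k-1)+1$ vertices suffice \cite{bss,ozaydin,volovikov}. For other $k$ this fails in high dimensions \cite{bfz,frick,mw}. Blagojevi\'c, Frick and Ziegler \cite[Conjecture 5.5]{bfz} conjectured that $(d+1)k$ vertices always suffice. A proof announced by Frick and Sober\'on \cite{fs} is incomplete, as their erratum explains, although their paper does cover the cases where $k+1$ is a prime power or $2k+1$ is a prime. To our knowledge, Corollary \ref{cor:top} is the first bound for all $k$ which exceeds $(d+1)k$ by an amount independent of $k$. In the plane it requires $3k+7$ vertices.
\end{remark}

\begin{remark}
The proof in \cite{dhl} applies one equivariant obstruction to all the families at once. We treat each family separately and combine the results by the Hopf trace formula. Condition (a) is handled without group actions, by a greedy packing made cell by cell, somewhat in the spirit of Aharoni and Haxell \cite{ah}. For $m=1$ and condition (b), Theorem \ref{thm:top} is a result of Karasev \cite[Section 5]{karasev} based on work of Volovikov, and Section \ref{sec:prime} adapts that argument to chain maps. The family $A$ in Section \ref{sec:examples} is a convex analogue of an example of Volovikov and Shchepin which is described in the same place.
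\end{remark}

\section{Proof of Theorems \ref{thm:mixed} and \ref{thm:top}}

We will show that a counterexample gives a chain map from $P$ to itself which has Lefschetz number $1$, yet has only zeros on its diagonal.

\subsection{Sparse systems}
All complexes are finite polyhedral complexes, and $C(E)$ denotes the cellular chain complex of $E$ with coefficients in $\F_p$. We write $e\preceq e'$ if $e$ is a face of $e'$. A cell {\em appears} in a chain if its coefficient is nonzero. A chain map is {\em unital} if it preserves the sum of the coefficients of every $0$-chain. Faces of $\Delta^{[n]}$ are identified with nonempty subsets of $[n]$. The following standard fact will be used several times (see \cite[Section 13]{munkres}).

\begin{lemma*}[Acyclic carrier lemma]
Suppose each cell $e$ of $E$ is assigned a nonempty contractible subcomplex $Z(e)$ of a complex $Z$, with $Z(e)\subset Z(e')$ whenever $e\preceq e'$. Then there is a unital chain map $C(E)\to C(Z)$ which sends each $e$ into $C(Z(e))$.
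\end{lemma*}

A {\em $k$-sparse system} on a simplicial complex $X$ assigns to each simplex $\sigma$ a collection $H_\sigma$ of nonempty subsets of $[n]$, closed under taking supersets, such that
\begin{enumerate}[(H1)]
\item $H_\sigma\subset H_\tau$ whenever $\tau\preceq\sigma$;
\item no $H_\sigma$ has $k$ pairwise disjoint members.
\end{enumerate}
The main step is

\begin{lemma}\label{lem:key}
Let $(n,t,k)$ be $p$-admissible and let $H$ be a $k$-sparse system on $X$. There is a unital chain map $\xi:C(X)\to C(\Delta^{[n]})$ such that, for every simplex $\sigma$ of dimension less than $t$, no member of $H_\sigma$ appears in $\xi(\sigma)$.
\end{lemma}

Its proof occupies Section \ref{sec:key}. We first derive the theorems from it.

\subsection{From convex sets to a continuous map}
Let $F_i=\{C^{(i)}_1,\dots,C^{(i)}_{n_i}\}$ be as in Theorem \ref{thm:mixed}. For each $a\in[n_1]\times\dots\times[n_m]$ pick a point $x_a\in C^{(1)}_{a_1}\cap\dots\cap C^{(m)}_{a_m}$, and define $f:P\to\R^d$ in barycentric coordinates by
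\[f(\lambda^1,\dots,\lambda^m)=\sum_a\lambda^1_{a_1}\cdots\lambda^m_{a_m}\,x_a.\]
Then $f(P_i(S))\subset\conv\big(\bigcup_{j\in S}C^{(i)}_j\big)$. The sets $S_1,\dots,S_{k_i}$ given by Theorem \ref{thm:top} thus yield a Tverberg $k_i$-partition of $F_i$, once the unused members are added to any part. It remains to prove Theorem \ref{thm:top}.

\subsection{The chain map \texorpdfstring{$\psi$}{}}
Suppose $f$ is a counterexample to Theorem \ref{thm:top}. We may assume that its target is a compact polyhedron $W$ of dimension at most $d$, since a map to $\R^d$ has its image in a large simplex. By compactness there is an $\varepsilon>0$ with the following property: for each $i$, no point of $W$ is within distance $\varepsilon$ of all the sets $f(P_i(S_1)),\dots,f(P_i(S_{k_i}))$ when $S_1,\dots,S_{k_i}$ are pairwise disjoint.

Let $X$ be a triangulation of $W$ whose simplices have diameter less than $\varepsilon$, and put
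\[H^i_\sigma=\{S\subset[n_i] : \text{every vertex of $\sigma$ is within $\varepsilon$ of } f(P_i(S))\}.\]
This is a $k_i$-sparse system on $X$. Let $\xi_i:C(X)\to C(\Delta^{[n_i]})$ be the chain map given by Lemma \ref{lem:key} for the triple $(n_i,t_i,k_i)$.

Next, take a simplicial approximation to $f$ on a subdivision of $P$. Composing it with the subdivision chain map gives a unital chain map $\varphi:C(P)\to C(X)$. If $\sigma$ appears in $\varphi(e)$, then every vertex of $\sigma$ is the image of a point of $e$ under the approximation, so it is within $\varepsilon$ of $f(e)$.

Finally, order the vertices of $X$ and let $\alpha:C(X)\to C(X)^{\otimes m}$ be the iterated Alexander--Whitney diagonal,
\[\alpha[v_0,\dots,v_j]=\sum_{0=j_0\leq j_1\leq\dots\leq j_m=j}[v_{j_0},\dots,v_{j_1}]\otimes\dots\otimes[v_{j_{m-1}},\dots,v_{j_m}].\]
Since $C(P)=C(\Delta^{[n_1]})\otimes\dots\otimes C(\Delta^{[n_m]})$, we obtain a unital chain map
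\[\psi=(\xi_1\otimes\dots\otimes\xi_m)\circ\alpha\circ\varphi\;:\;C(P)\to C(P).\]

\subsection{Finishing the proof}
As $P$ is contractible, the Hopf trace formula gives $\sum_j(-1)^j\tr\psi_j=1$. Hence some face $e=S_1\times\dots\times S_m$ of $P$ appears in $\psi(e)$. This means that some simplex $\sigma$ appearing in $\varphi(e)$ has faces $\sigma_1,\dots,\sigma_m$ such that $S_i$ appears in $\xi_i(\sigma_i)$ for every $i$, and
\[\dim\sigma_1+\dots+\dim\sigma_m=\dim\sigma\leq d<t_1+\dots+t_m.\]
Choose $i$ with $\dim\sigma_i<t_i$. Every vertex of $\sigma_i$ is within $\varepsilon$ of $f(e)\subset f(P_i(S_i))$, so $S_i\in H^i_{\sigma_i}$. This contradicts the choice of $\xi_i$. \qed

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

Because $\Delta^{[n]}$ is acyclic, a unital chain map defined on a skeleton of $X$ extends to all of $X$. We may therefore assume that $\dim X\leq t-1$. The three conditions (a), (b), (c) are treated in turn.

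\subsection{Arbitrary \texorpdfstring{$k$}{k}}
Assume $n>t\big(k-1+\binom t2\big)$. At a single vertex $v$, one could greedily remove disjoint members of $H_v$ of size at most $t$. This stops after at most $k-1$ steps, and the remaining elements span a simplex in which $\xi$ may take its values. We will interpolate between the choices made at different vertices one step at a time. The point is that a cell of dimension $j$ then sees only $j$ alternative choices in total, however large $k$ is.

\medskip
\noindent{\em A tower of complexes.}
A {\em flag} of a complex $E$ is a nonempty set of cells which is totally ordered by $\preceq$. The flags are the simplices of the barycentric subdivision $\sd E$. Put $E_0=X$, and for $1\leq r\leq k$ let
\[E_r\subset E_{r-1}\times\sd E_{r-1}\]
be the subcomplex with cells $e\times\Gamma$, where $e\preceq\min\Gamma$. Thus a cell of $E_r$ has the form
\begin{equation}\label{eq:cell}
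c=\sigma\times\Gamma_1\times\dots\times\Gamma_r,
\end{equation}
where $\sigma\in X$, and $\Gamma_u$ is a flag of $E_{u-1}$ all of whose members have
\[c_{u-1}:=\sigma\times\Gamma_1\times\dots\times\Gamma_{u-1}\]
as a face. The faces of $c$ arise by passing to a nonempty subset in each factor. Dimension increases strictly along a flag, so $\dim(e\times\Gamma)\leq\dim(\max\Gamma)$. By induction,
\begin{equation}\label{eq:dim}
\sum_{u=1}^r(|\Gamma_u|-1)\leq\dim c\leq t-1.
\end{equation}

Assign to each cell a simplex of $X$ by setting $\kappa(\sigma)=\sigma$ on $E_0$ and $\kappa(e\times\Gamma)=\kappa(\max\Gamma)$ on $E_r$. By induction $\kappa$ is order preserving on each $E_r$. Hence $\kappa(c_{u-1})\preceq\kappa(b)\preceq\kappa(c_u)$ for $b\in\Gamma_u$, and so
\begin{equation}\label{eq:kappa}
\sigma\preceq\kappa(b)\preceq\kappa(c)\qquad\text{for all }b\in\Gamma_1\cup\dots\cup\Gamma_r.
\end{equation}

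For a cell $b$ of $E_{r-1}$, consider the subcomplex of $E_r$ formed by the cells $e\times\Gamma$ with $\max\Gamma\preceq b$. Along with $e\times\Gamma$ it contains $e\times(\Gamma\cup\{b\})$. It therefore deformation retracts onto the polytope $b\times\{b\}$ and is contractible. Each of its cells $c$ satisfies $\kappa(c)\preceq\kappa(b)$. Applying the acyclic carrier lemma at each level and composing, we get a unital chain map $\theta:C(X)\to C(E_k)$ such that
\begin{equation}\label{eq:theta}
c\text{ appears in }\theta(\sigma)\implies\kappa(c)\preceq\sigma.
\end{equation}

\medskip
\noindent{\em The greedy labels.}
By recursion on $r=0,\dots,k-1$, we give each cell $c$ of $E_r$ a {\em label} $Q(c)\subset[n]$. For $c$ as in \eqref{eq:cell}, let
\[R(c)=\bigcup\{Q(b):b\in\Gamma_1\cup\dots\cup\Gamma_r\},\]
so that $R(c)=\emptyset$ when $r=0$. If $H_{\kappa(c)}$ has a member of size at most $t$ which is disjoint from $R(c)$, let $Q(c)$ be such a member. Otherwise call $c$ {\em stuck} and put $Q(c)=\emptyset$. Note that $c\preceq c'$ implies $R(c)\subset R(c')$.

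Now let $c=\sigma\times\Gamma_1\times\dots\times\Gamma_k$ be a cell of $E_k$. We claim that some $\Gamma_u$ consists entirely of stuck cells. If not, pick $b_u\in\Gamma_u$ which is not stuck, for each $u$. For $u<u'$ the cell $b_{u'}$ has $c_{u'-1}$ as a face, so its $u$th flag contains $b_u$, and $Q(b_u)\subset R(b_{u'})$. Thus $Q(b_1),\dots,Q(b_k)$ are pairwise disjoint. By \eqref{eq:kappa} and (H1) they all belong to $H_\sigma$, contrary to (H2).

In particular, for a vertex $v=v_0\times\{b_1\}\times\dots\times\{b_k\}$ of $E_k$, one of $b_1,\dots,b_k$ is stuck. Let $b(v)$ be the first such cell.

\medskip
\noindent{\em Counting labels.}
We show that, for every cell $c=\sigma\times\Gamma_1\times\dots\times\Gamma_k$ of $E_k$,
\begin{equation}\label{eq:count}
\Big|\bigcup_{v\text{ a vertex of }c}R(b(v))\Big|\leq t\Big(k-1+\binom t2\Big)<n.
\end{equation}
Let $r$ be the first index for which $\Gamma_r$ consists entirely of stuck cells. For each $u<r$ fix a cell $a_u\in\Gamma_u$ which is not stuck. Let $u_1<\dots<u_l=r$ be the indices $u\leq r$ for which $\Gamma_u$ contains a stuck cell, and put $z_j=\max\Gamma_{u_j}$. For each vertex $v$ of $c$, the cell $b(v)$ lies in some $\Gamma_{u_j}$, and then $R(b(v))\subset R(z_j)$.

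Write $z_j=\sigma'\times\Gamma'_1\times\dots\times\Gamma'_{u_j-1}$. Since $c_{u_j-1}\preceq z_j$, we have $\Gamma_u\subset\Gamma'_u$ for $u<u_j$. By \eqref{eq:dim}, the flags $\Gamma'_u$ together have at most $t-1$ members other than the cells $a_u$. At least $j-1$ of these members are stuck, namely one in each of $\Gamma_{u_1},\dots,\Gamma_{u_{j-1}}$, and their labels are empty. Hence $j\leq t$, and $R(z_j)$ is covered by $Q(a_1),\dots,Q(a_{r-1})$ and at most $t-j$ further labels. The union in \eqref{eq:count} is therefore covered by at most
\[(r-1)+\sum_{j=1}^l(t-j)\leq k-1+\binom t2\]
labels, each of size at most $t$. This proves \eqref{eq:count}.

\medskip
\noindent{\em The map $\xi$.}
For a cell $c$ of $E_k$, let $Z(c)\subset\Delta^{[n]}$ be the union of the simplices $\Delta^{[n]\setminus R(b(v))}$ over the vertices $v$ of $c$. By \eqref{eq:count} these simplices have a common vertex, so $Z(c)$ is a cone. It also grows with $c$. The acyclic carrier lemma gives a unital chain map $\eta:C(E_k)\to C(\Delta^{[n]})$ which sends $c$ into $C(Z(c))$. Put $\xi=\eta\circ\theta$.

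Suppose $S$ appears in $\xi(\sigma)$. Then $|S|=\dim\sigma+1\leq t$, and $S$ appears in $\eta(c)$ for some $c$ appearing in $\theta(\sigma)$. So $S$ is disjoint from $R(b)$, where $b=b(v)$ for some vertex $v$ of $c$. As $b$ is stuck, $S\notin H_{\kappa(b)}$. By \eqref{eq:kappa} and \eqref{eq:theta} we have $\kappa(b)\preceq\kappa(c)\preceq\sigma$, so (H1) gives $S\notin H_\sigma$, as required.

\subsection{Prime powers}\label{sec:prime}
Assume $k=p^a$ and $n\geq tk$. By discarding elements of $[n]$ we may take $n=tk$. We may also take $t\geq2$, since for $t=1$ condition (a) holds. Suppose that the map $\xi$ does not exist.

\medskip
\noindent{\em A chain map in the other direction.}
In the vector space of degree preserving linear maps $C(X)\to C(\Delta^{[n]})$, let $U$ be the subspace of maps for which no member of $H_\sigma$ appears in the image of $\sigma$, for any $\sigma$. Let $V$ be the subspace of maps $\partial h+h\partial$ with $h$ of degree $1$. Let $\xi^0$ be the unital chain map which sends every vertex to the vertex $1$ and every other simplex to zero. All maps in $\xi^0+V$ are unital chain maps, so our assumption gives $\xi^0\notin U+V$. Hence some linear functional $\ell$ vanishes on $U+V$ and has $\ell(\xi^0)=1$. We can write
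\[\ell(\xi)=\sum_j(-1)^j\tr(g_j\xi_j)\]
for a degree preserving linear map $g:C(\Delta^{[n]})\to C(X)$.

If $h$ has a single nonzero component $h_j:C_j(X)\to C_{j+1}(\Delta^{[n]})$, then
\[0=\ell(\partial h+h\partial)=(-1)^j\tr\big((g_j\partial-\partial g_{j+1})h_j\big).\]
As $h_j$ is arbitrary, $g$ is a chain map. The equation $\ell(\xi^0)=1$ says that the coefficients of $g(\{1\})$ sum to $1$, and since $\Delta^{[n]}$ is connected, $g$ is unital. Finally, the vanishing of $\ell$ on $U$ says that
\begin{equation}\label{eq:support}
\sigma\text{ appears in }g(S)\implies S\in H_\sigma.
\end{equation}

\medskip
\noindent{\em The equivariant obstruction.}
Let $G=(\mathbb Z_p)^a$ permute the factors of $k$-fold products by its regular action. For a bounded chain complex $C$ of $\F_p[G]$-modules, write $H_G^*(C)$ for the cohomology of $\operatorname{Hom}_G(M\otimes C,\F_p)$, where $M$ is a free resolution of $\F_p$. This is a contravariant functor which turns quasi-isomorphisms into isomorphisms. On the cellular chains of a complex whose cells are permuted by $G$, it gives the Borel cohomology. We use the following consequence of the localization theorem.

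\begin{theorem*}[Borel; see {\cite[Chapter IV, \S1]{hsiang}}]
If $G=(\mathbb Z_p)^a$ acts without fixed points on a finite complex $Y$, then the natural map $H^*(G;\F_p)\to H_G^*(Y;\F_p)$ is not injective.
\end{theorem*}

Let $D\subset(\Delta^{[n]})^k$ be the deleted product, whose cells are $S_1\times\dots\times S_k$ with the $S_j$ pairwise disjoint. It has dimension $q=n-k=k(t-1)$ and is $(q-1)$-connected \cite{bss}. Let $Y\subset X^k$ be the subcomplex formed by the cells $\sigma_1\times\dots\times\sigma_k$ with $\sigma_1\cap\dots\cap\sigma_k=\emptyset$. It is $G$-invariant and misses the diagonal, so it has no fixed point.

The unital chain map $g^{\otimes k}$ is $G$-equivariant, and it takes $C(D)$ into $C(Y)$. Indeed, suppose $\sigma_1\times\dots\times\sigma_k$ appears in the image of the cell $S_1\times\dots\times S_k$ of $D$. If the $\sigma_j$ had a common vertex $v$, then \eqref{eq:support} and (H1) would put all the $S_j$ in $H_v$, contrary to (H2).

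Moreover, $g^{\otimes k}$ vanishes on the module $Z_q$ of $q$-cycles of $D$. For such a cycle is the boundary of a $(q+1)$-chain of $(\Delta^{[n]})^k$, and that chain is sent to zero because $\dim X^k\leq q$. With $T=C(D)/Z_q$, we thus have equivariant chain maps
\[T\longrightarrow C(Y)\longrightarrow\F_p,\]
the second being the augmentation. Since $T$ has the homology of a point and the first map is unital, the composition is a quasi-isomorphism. So the composition
\[H^*(G;\F_p)\to H^*_G(Y;\F_p)\to H^*_G(T)\]
is an isomorphism, and its first map is injective. This contradicts Borel's theorem.

\subsection{The case \texorpdfstring{$t=2$}{t=2}}
We may assume $n=2k$. For each vertex or edge $\sigma$ of $X$, let $G_\sigma$ be the graph on $[n]$ whose edges are the pairs which are not in $H_\sigma$. Suppose all components of $G_\sigma$ have at most $k$ vertices. List the elements of $[n]$ component by component, and pair the $j$th element with the $(j+k)$th. Each pair meets two components, so we get $k$ disjoint members of $H_\sigma$, contrary to (H2).

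Hence $G_\sigma$ has a unique component $K_\sigma$ with more than $k$ vertices. Every $j\in K_\sigma$ lies on an edge, so $\{j\}\notin H_\sigma$, because $H_\sigma$ is closed under supersets. If $v$ is an endpoint of an edge $\sigma$, then $G_v\subset G_\sigma$ by (H1), and so $K_v\subset K_\sigma$. Define $\xi$ by sending each vertex $v$ to a vertex of $K_v$, and each edge $\sigma$ to a path in $K_\sigma$ joining the images of its endpoints. This completes the proof of Lemma \ref{lem:key}. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:examples}

All sets in this section are compact. Repeated members can therefore be made distinct, if desired, by thickening them by different small amounts.

\subsection{Two families}

\begin{lemma}\label{lem:pair}
Let $t,t'\geq1$ and $k,k'\geq2$, with $k\geq t$. There are families $A$ and $B$ of convex sets in $\R^{t+t'-1}$ with the colorful intersection property, of sizes
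\[|A|=tk-1,\qquad |B|=t'(k'-1)+\big\lfloor\tfrac{k'-1}t\big\rfloor,\]
such that $A$ has no Tverberg $k$-partition and $B$ has no Tverberg $k'$-partition.
\end{lemma}

\begin{proof}
First let $t'=1$. Let $K$ be a $t$-simplex with vertices $e_0,\dots,e_t$ and barycentric coordinates $\lambda_0,\dots,\lambda_t$. Put $u=\lfloor(k'-1)/t\rfloor$, choose $\delta$ with $\frac u{ut+1}<\delta<\frac1t$, and define
\[A_j=\{\lambda\in K:\lambda_j\geq1-\delta\},\qquad B_j=\{\lambda\in K:\lambda_j\geq\delta\}.\]
Then $(1-\delta)e_i+\delta e_j\in A_i\cap B_j$ for all $i$ and $j$.

Let $A$ consist of $tk-1$ copies of the sets $A_j$, each used at most $k-1$ times. This is possible since $k\geq t$. Suppose $\lambda$ is the common point of a Tverberg $k$-partition of $A$. Each $A_j$ is absent from some part, so $\lambda_j\leq\delta$ for every $j$. Some part has at most $t-1$ members and thus omits two of the sets, say $A_0$ and $A_1$, which gives $\lambda_0+\lambda_1\leq\delta$. Then $1=\sum\lambda_j\leq t\delta<1$, a contradiction.

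Let $B$ consist of $u$ copies of each $B_j$ and $k'-1-ut$ copies of $K$, so that $|B|=k'-1+u$. Suppose $\lambda$ is the common point of a Tverberg $k'$-partition of $B$. At least $ut+1$ parts contain no copy of $K$. For each such part, the sum of $\lambda_j$ over the sets $B_j$ in it is at least $\delta$. Adding these inequalities gives $(ut+1)\delta\leq u\sum\lambda_j=u$, again a contradiction.

To pass from $t'$ to $t'+1$, suppose that $A$ and $B$ lie in a polytope $K$. Multiply the members of $A$ by $[0,1]$ and those of $B$ by $\{0\}$, and add $k'-1$ copies of $K\times\{1\}$ to $B$. The colorful intersection property persists, and $A$ still has no Tverberg $k$-partition. In a Tverberg $k'$-partition of the new family $B$, some part contains no new set, so the common point has last coordinate $0$. The old members of the parts would then form a Tverberg $k'$-partition of the old family.
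\end{proof}

\subsection{Taking products}
Suppose we are given several systems of families, each with the colorful intersection property, lying in polytopes $K_1,\dots,K_r$. Multiply every member of the $j$th system by all the polytopes other than $K_j$. The resulting families in $K_1\times\dots\times K_r$ together have the colorful intersection property. By projecting, we see that no new Tverberg partition is created. Deleting members from a family does not create one either.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Apply Lemma \ref{lem:pair} with $t'=t$ and $k'=k$. Since $k>t(t-1)$, we have $k\geq t$ and $|B|\geq t(k-1)+t-1$. This gives two families of $tk-1$ sets in $\R^{2t-1}$, neither of which has a Tverberg $k$-partition. The case $t'=1$ also gives a single such family in $\R^t$. Take the product of $m-s$ copies of the pair and $2s-m$ copies of the single family. The result has $m$ families, and it lies in dimension
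\[(m-s)(2t-1)+(2s-m)t=m(t-1)+s=d.\]
Hence $N(d,m,k)\geq tk$. The last assertion now follows from Theorem \ref{thm:main}(ii).
\end{proof}

\begin{proof}[Proof of the claims in Remark \ref{rem:mixed}]
Assume $k_1\geq t_1$, $k_2>t_1t_2$, and $k_i>t_i$ for $i\geq3$. Lemma \ref{lem:pair} gives families in $\R^{t_1+t_2-1}$ with $|F_1|=t_1k_1-1$ and $|F_2|\geq t_2k_2$. For $i\geq3$, let $F_i$ consist of $k_i-1$ copies of each vertex of a $t_i$-simplex. This family has at least $t_ik_i$ members and no Tverberg $k_i$-partition. The product lies in dimension $\sum t_i-1=d$, which proves the first claim.

For the second, take $(t,t',k,k')=(2,1,2,3)$ in Lemma \ref{lem:pair}. We get two families of three sets in the plane, one with no Tverberg $2$-partition and the other with no Tverberg $3$-partition, although $\sum(n_i-k_i+1)/(k_i-1)=\frac52>2$.
\end{proof}

\end{document}
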